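\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

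\begin{document}
\title{Finite-Time Blow-Up of the Velocity for Smooth Solutions to the Incompressible Euler Equations on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recent work has shown that a smooth solution of the unforced 3D Euler equation can lose regularity through unbounded growth of its vorticity. We prove that the velocity itself can tend to infinity in finite time. The initial datum is smooth and axisymmetric and has finite energy, and there is no force and no boundary.
\end{abstract}
\tableofcontents

\section{Introduction}

Can an ideal fluid, left to itself, accelerate some of its particles to infinite speed? We show that it can. The proof combines two classical instabilities. The centrifugal instability turns an extremely small perturbation of the data into a weak but very thin shear layer. The Kelvin--Helmholtz instability then concentrates the circulation of the layer, and so trades thinness for speed. The first process gains an exponential factor, while the second costs only a power. We repeat the two infinitely often in finite time.

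\subsection{The Euler equation}

We study
\begin{equation}\label{Euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0
\end{equation}
on $\R^3$. A divergence-free $u_0\in H^\infty=\bigcap_mH^m$ has a unique local solution in $H^\infty$. It conserves energy, and it continues for as long as the maximum of the vorticity is integrable in time \cite{BKM}. We now know that continuation can fail. This can happen while $u$ stays bounded in $C^\alpha$ for every $\alpha<1$ \cite{BCH}, so the following question is a separate one.

\begin{question}\label{Q}
Is there a smooth finite-energy solution of \eqref{Euler} on $[0,T)$, with $T<\infty$, whose velocity is unbounded?
\end{question}

\subsection{The axisymmetric equation}

Let $r$ be the distance to the $x_3$-axis. Write an axisymmetric field as $u=v+r^{-1}\Gamma\be_\varphi$, where $v$ lies in the meridional plane. Then \eqref{Euler} becomes
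\begin{equation}\label{axi}
\partial_tv+v\cdot\nabla v+\nabla p=\frac{\Gamma^2}{r^3}\be_r,\qquad \partial_t\Gamma+v\cdot\nabla\Gamma=0,\qquad \dv v=0 .
\end{equation}
Thus $\Gamma^2$ acts as a buoyancy. A front across which it decreases outward is unstable, and the pressure is strongly concave there.

\subsection{Statement of the Main Theorem}

\begin{theorem}\label{main}
There are $0<T<\infty$ and a divergence-free axisymmetric $u_0\in H^\infty(\R^3)$ for which the solution of \eqref{Euler} belongs to $C^\infty([0,T);H^m(\R^3))$ for every $m$ and satisfies
\[
\lim_{t\to T}\|u(t)\|_{L^\infty}=+\infty .
\]
\end{theorem}

\begin{remark}
The swirl is compactly supported away from the axis and stays bounded. It is the meridional velocity that blows up, and it does so in a bounded region. By scaling, $T$ can be prescribed.
\end{remark}

\begin{remark}
We do not obtain a power-law rate, stability of the blow-up, or compact support of $u_0$. The theorem does not give a singularity for the Navier--Stokes equations.
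\end{remark}

\subsection{Previous works on singularity formation}

Elgindi \cite{E} proved blow-up on $\R^3$ for $C^{1,\alpha}$ velocities with $\alpha$ small, and finite-energy examples followed in \cite{EGM}. The whole range $\alpha<\frac13$ is treated in \cite{Sh,Ch,SWZZ}. Elgindi and Pasqualotto \cite{EP} used the centrifugal instability in the $C^{1,\alpha}$ class. Chen and Hou \cite{CH} treated smooth data in the presence of a wall.

A second approach, due to C\'ordoba, Mart\'inez-Zoroa and their collaborators \cite{CMZZ,CMZ,CLM}, builds a cascade in which each layer amplifies the next. Alp\"oge and Buckmaster \cite{AB} carried it to smooth forces. Unforced blow-up from smooth data was proved by OpenAI \cite{OE} on $\R^3$ (see the exposition \cite{Z}), and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} on the torus. The works closest to ours are the unforced axisymmetric constructions of Shao, Wei and Zhang \cite{SWZ} and of Bang, Cheskidov and Hou \cite{BCH}. Both build on the Boussinesq construction of Chen, Hou and Xiang \cite{CHX}.

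We borrow several ideas from these papers. From \cite{OE} we take the correction of errors by a two-point boundary value problem in time, and the use of one-sided profiles to preserve an upper bound on the pressure Hessian. Such a bound is the condition for a flow to minimize the action \cite{Br}. The amplitude equation of Section \ref{sec:model} appears in \cite{CHX,SWZ,BCH}, as does the idea of starting a new layer when the shear of the old one returns to zero. Smoothing between the stages is used in \cite{BCH}.

Singularities of vortex sheets were predicted by Moore \cite{Mo} and constructed in \cite{DR,CO} by treating the equation as elliptic in space-time. Wu \cite{Wu} developed this view for chord-arc sheets, prescribing half of $\log z_\alpha$. Section \ref{sec:sheet} follows the same philosophy. Thin layers with analytic data were related to sheets in \cite{BP}.

\subsection{Vorticity vs.\ velocity and forced vs.\ unforced}

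The Euler results above concern derivatives of the velocity. Unbounded velocity was obtained for the Navier--Stokes equations with a smooth force in \cite{ON}. To our knowledge, Question \ref{Q} was open even for $C^{1,\alpha}$ data.

A force can absorb a small error, whereas in \eqref{Euler} the error must be removed in the presence of violent instabilities. The upper bound on the pressure Hessian serves this purpose in the earlier cascades, but it fails on a sheet that rolls up. The following three ingredients allow us to proceed.
\begin{enumerate}
\item We construct a periodic vortex sheet that is flat at $t=-\infty$ and whose strength blows up at a power rate (Theorem \ref{thm:sheet}).
\item We insert this sheet, to infinite order, into a smooth thin layer. A div--curl identity shows that the boundary value problem stays coercive (Proposition \ref{prop:KH}).
\item We drive the cascade by a \emph{double} zero of the shear. The gain at each stage is then exponential in a power of the current frequency, which pays for every polynomial loss (Lemma \ref{lem:model} and Proposition \ref{prop:ridge}).
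\end{enumerate}
No earlier blow-up theorem is used in the proof.

\subsection{Organization}

Section \ref{sec:setup} formulates the induction. Section \ref{sec:model} studies the ordinary differential equation behind it, and Section \ref{sec:linear} inverts the linearized Euler equation. Section \ref{sec:layer} constructs thin layers. Sections \ref{sec:sheet} and \ref{sec:glue} construct the singular sheet and place it in a layer. Section \ref{sec:final} proves Theorem \ref{main}.

\subsection{Notation}\label{sec:notation}

\subsubsection*{Variables and norms}
The meridional plane has coordinates $(x_3,r)$ and basis $\be_1,\be_2$. We put $v^\perp=(-v_2,v_1)$ and $v\times w=v^\perp\cdot w$. Apart from $u$ itself, maps and fields on $\R^3$ commute with the rotations and reflections that fix the axis, and we identify them with their meridional restrictions. The norm of $H^k([0,T]\times\R^3)$ is $\|\cdot\|_k$, and $\mathbb P$ is the Leray projector. For a matrix $\cH$, we write $\cH_+=\max(0,\max_{|v|=1}\cH(v,v))$.

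\subsubsection*{Orders of magnitude}
Our objects depend on a parameter that tends to infinity along a sequence. Given a scale $\Lambda\to\infty$, we write $f\preceq g$ if $|f|\le\Lambda^{o(1)}g$, and $f\succeq g$ if $f\ge\Lambda^{-o(1)}g$. In Sections \ref{sec:layer} and \ref{sec:glue}, $O(g)$ denotes a quantity $\preceq |g|$.

A function is \emph{tame} if each of its derivatives is $\preceq1$. It is \emph{moderate} if each derivative is at most a power of $\Lambda$, and \emph{negligible} if each is $\lesssim\Lambda^{-N}$ for all $N$. These bounds are taken in $L^2\cap L^\infty$, and for a map $X$ they refer to $X-\id$. For the right side of a divergence equation they include the $\dot H^{-1}$ norm. This norm is automatically controlled for divergences, compactly supported functions and products, since $L^1\cap L^2\subset\dot H^{-1}(\R^3)$.

We often use the following \emph{diagonal argument}. Suppose that, for each fixed $N$, a construction obeys bounds $\Lambda^{o(1)}$ and leaves an error $\lesssim\Lambda^{-N}$ in the first $N$ norms. If $N\to\infty$ slowly enough, the bounds persist and the error is negligible. Similarly, if $B\to\infty$ slowly enough, a $\Lambda$-negligible function is $\Lambda^B$-negligible, while every $\Lambda$-moderate function is $\Lambda^B$-tame.

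\section{The Setup}\label{sec:setup}

One stage of the construction runs as follows:
\begin{gather*}
\text{unstable front}\implies\text{thin shear layer}\implies\text{roll-up}\implies\text{large velocity},\\
\text{the same front, at another point}\implies\text{a much steeper unstable front}.
\end{gather*}

\subsection{Passing to particle paths}

Fix a nonzero axisymmetric $\Gamma\in C_c^\infty(\{r>3\})$ and put $\varrho=\Gamma^2$. This is a function of the particle label $x$, and it never changes. A \emph{path} is a map $X:[0,T]\times\R^3\to\R^3$ with $X-\id\in H^\infty$, $|X-\id|\le1$ and $\det\nabla X\ge\frac12$. Each $X(t)$ is a diffeomorphism. With $r=r(X)$, set
\[
F=\varrho\, r^{-3}\be_2,\qquad F'=-3\varrho\, r^{-4}\be_2\otimes\be_2,\qquad G=F-X_{tt}.
\]
The \emph{residual} of $X$ is
\[
\cR(X)=\big(\mathbb P(\nabla X^TG),\ \nabla\Delta^{-1}(\det\nabla X-1)\big).
\]
If it vanishes, then $G=\nabla p\circ X$ for some $p$, and $(X_t\circ X^{-1},\Gamma\circ X^{-1})$ solves \eqref{axi}. Define
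\[
H=\nabla X^{-T}\nabla G^T,\qquad \cH=H-F'.
\]
For a solution, $H$ is the pressure Hessian. For a moderate path with negligible residual, $H$ is symmetric and the local consequences of \eqref{axi} hold, up to negligible errors that we do not display.

Under a variation $J=\nabla X\,Y$ we have
\begin{equation}\label{variation}
\delta(\nabla X^TG)=\nabla(J\cdot G)-\nabla X^T(J_{tt}+\cH J),\qquad \delta\det\nabla X=\dv(Y\det\nabla X).
\end{equation}
We call $J$ \emph{admissible} if $Y\in H^1_0(0,T;L^2)$ and $\dv Y=0$. We call $X$ \emph{coercive} if
\begin{equation}\label{coercive}
\iint\cH(J,J)\,dx\,dt\le\frac12\iint|J_t|^2\,dx\,dt\qquad\text{for all admissible }J.
\end{equation}

\subsection{The induction}

Let $\sigma(\vartheta)=\vartheta^2/2-\vartheta^3/3$. A small constant $T_0>0$ is fixed in Section \ref{sec:start}.

\begin{definition}
A \emph{$(P,M)$-state} consists of times $T_0\le t_1<T\le1$, a path $X$ on $[0,T]$, a compact set $E$ of labels and a radial segment $I$ in the meridional plane, with the following properties.
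\begin{enumerate}
\item[(S1)] $\|X-\id\|_k\le P^{k+1}$ for $k\le M$, $\ \|\cR(X)\|_0\le P^{-M}$, and $|X-\id|\le1-1/P$.
\item[(S2)] For all admissible $J$,
\[
\int_0^T\sup_{x\notin E}\cH_+\,dt\le\frac1{10}-\frac1P,\qquad
\int_0^T\!\!\int_E\cH(J,J)\le\Big(\frac12-\frac1P\Big)\int_0^T\!\!\int_E|J_t|^2 .
\]
\item[(S3)] The arc $X(t_1)^{-1}(I)$ is at distance at least $1/P$ from $E$. The segment is parametrized by $k\in[1,10^6]$, with $C^3$ norm at most $P$ and speed at least $1/P$. On the arc put
\[
e(t)=\nabla X(t)\nabla X(t_1)^{-1}\be_2,\qquad \gamma(t)=-r^{-3}\,\nabla\varrho\cdot\nabla X(t_1)^{-1}\be_2 .
\]
Let $\lambda=P^{1/50}$, $h=2(T-t_1)$ and $t=t_1+h\vartheta$. Then for $0\le\vartheta\le\frac12$, with a fixed sign,
\begin{equation}\label{steer}
e_1=\pm k\lambda\sigma\,(1+\delta_1)+\delta_2,\qquad e_2=1-k\sigma\sigma''+\delta_3,\qquad h^2\gamma=k\lambda^2(1+\delta_4),
\end{equation}
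where $\|\delta_i\|_{C^3(k,\vartheta)}\le\lambda^{-1/2}$.
\end{enumerate}
\end{definition}

The set $E$ holds the layers that have already rolled up. Condition (S3) describes a segment that crosses an unstable front and is slowly tilted by its shear.

\begin{remark}\label{rem:stable}
For each label, $\sup_t|J|^2\le\int|J_t|^2dt$. Hence (S2) implies \eqref{coercive}. Condition (S2) also survives a decrease of $T$, because $J$ can be extended by zero.

Suppose that on $E$ the quantities $\nabla X$, $\nabla X_t$ and $\cH$ are bounded by $N\ge2$. Suppose that they change by at most $\eta\le N^{-C}$, the first two uniformly and the third in $L^1_tL^\infty_x$. Admissible fields of the old and new paths correspond by $\tilde J=\nabla\tilde X\nabla X^{-1}J$. So the constant in the second inequality of (S2) changes by at most $N^C\eta$.
\end{remark}

\begin{proposition}\label{prop:step}
For every $M$ there are $(P,M)$-states with $P$ arbitrarily large. Moreover, there is an absolute constant $M_0$ with the following property. For each $M\ge M_0$ there is $P_M$ such that every $(P,M)$-state with $P\ge P_M$ is followed by a $(P',M+1)$-state, denoted by primes, for which:
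\begin{enumerate}
\item $P'\ge2P$, $\ E'\supset E$, $\ t_1<t_1'<T'<T$ and $T'-t_1'\le1/P$;
\item $\|X'-X\|_{H^m([0,t_1]\times\R^3)}\le1/P$ for $m=\lfloor M/M_0\rfloor$;
\item $|X'_t-X_t|\le1/P$ on $[0,T']\times E$;
\item some label in $E'$ has $|X'_t|\ge P$ throughout $[t_1',T']$.
\end{enumerate}
\end{proposition}

\section{The Fundamental Model}\label{sec:model}

\subsection{Origin}

Take an arc of labels with parameter $s$, and put $e=\partial_sX$ and $\gamma=-r^{-3}\partial_s\varrho$. Differentiating the definition of $G$ gives
\begin{equation}\label{dG}
\partial_sG=F'e-\gamma\be_2-e_{tt}.
\end{equation}
Let the fluid on one side of the arc slip by $J=Ae$ relative to the other side. By \eqref{dG}, the tangential equation $e\cdot(J_{tt}+\cH J)=0$ reads
\begin{equation}\label{amp}
(|e|^2A_t)_t=\gamma e_2A .
\end{equation}
For a positive solution we define
\begin{equation}\label{OmegaPi}
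\Omega=|e|^2\frac{A_t}{A},\qquad \Pi=\gamma e_1A-2A_t\,e\times e_t,\qquad\text{so that}\quad \Omega_t=\gamma e_2-\frac{\Omega^2}{|e|^2}.
\end{equation}
Here $\Omega$ measures the shear across the arc. We will see that $\Pi$ determines the sign of the pressure Hessian on it.

With $\bt=e/|e|$ and $y=|e|A$, equation \eqref{amp} becomes
\begin{equation}\label{W}
y_{tt}=Wy,\qquad W=|\bt_t|^2-\cH(\bt,\bt)=|\bt_t|^2+\frac{e\cdot e_{tt}+\gamma e_2}{|e|^2}.
\end{equation}

\subsection{Analysis}

On the arc of (S3), let $s$ be the radial coordinate at time $t_1$. Let $A$ be the solution with $y_t(s,0)=0$ and $A(s,T)=1$.

\begin{lemma}\label{lem:model}
Let $P\to\infty$ and let $X$ be $P$-moderate. Assume (S3), with $2\lambda^{-1/2}$ in place of $\lambda^{-1/2}$, and assume $\int\cH_+dt\le\frac1{10}$ on the arc. Then the following hold along a subsequence.
\begin{enumerate}
\item[(a)] $A>0$, the derivatives of $\log A$ of positive order are moderate, and $A(s,t')\le P^CA(s,t)$ for $t'\le t$.
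\item[(b)] $A\le\exp(-\lambda^{1/3})$ for $t\le t_1+h\lambda^{-1/2}$, and $\pm\Pi\ge P^{-C}A$ at all later times.
\item[(c)] There is a point $(s_*,t_*)$, whose coordinates $(k,\vartheta)$ converge in $(50,10^6)\times(0,\frac12)$, at which
\[
\Omega=\Omega_t=0,\qquad \Omega_{tt}\ge P^{-C},\qquad|\Omega_s|\ge P^{-C}.
\]
\item[(d)] For $\vartheta$ in a compact subset of $(0,\frac12]$ we have $A\ge P^{-C}$, and also $\Omega\ge P^{-C}$ if $k\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The past.} Since $W\ge-\cH_+$, the Riccati equation for $y_t/y$ gives $-\frac15\le y_t/y\le P^C$. The $s$-derivatives of $y_t/y$ solve linear equations with integrating factor $(y(t')/y(t))^2\le2$. This proves (a).

\emph{Step 2: Growth.} Let primes denote $\partial_\vartheta$ and put $R=y'/y$, so that $R'+R^2=h^2W$. From \eqref{steer},
\[
|e|^2\approx1+\lambda^2\vartheta^4,\qquad|e\times e'|\lesssim1+\lambda\vartheta,\qquad e\cdot e''+h^2\gamma e_2=k\lambda^2(1+o(1)).
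\]
In the last expression the two terms $k^2\lambda^2\sigma\sigma''$ have cancelled, and the $o(1)$ holds in $C^1$. Therefore
\begin{equation}\label{Wbounds}
h^2W\approx\min(\lambda^2,\vartheta^{-4}),\qquad|\partial_kW|\lesssim W,\qquad h^2W\to\frac1{k\sigma^2}\quad\text{in }C^1_{\rm loc}(\vartheta>0).
\end{equation}
Comparison in the Riccati equation gives $0\le R\lesssim\vartheta^{-2}$ for $\vartheta\ge\lambda^{-1/2}$. It also gives
\begin{equation}\label{gain}
y(\vartheta_1)/y(\vartheta)\lesssim\exp\big(-c\min(\vartheta_1^{-1},\lambda^{1/2})\big)\qquad\text{if }\vartheta\ge2\max(\vartheta_1,\lambda^{-1/2}).
\end{equation}
Together with (a), this proves the first half of (b). For the second half write $h^2\Pi/A=h^2\gamma e_1-2(A'/A)\,e\times e'$. When $\vartheta\ge\lambda^{-1/2}$, the first term has the sign $\pm$ and size at least $c\lambda^3\vartheta^2$. The second is at most $C\lambda^2\vartheta$, which is much smaller.

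\emph{Step 3: The limit.} Along a subsequence, $R$ converges locally uniformly in $\vartheta>0$ to a nonnegative solution of $R_\infty'+R_\infty^2=1/(k\sigma^2)$. Indeed,
\[
\partial_kR(\vartheta)=\frac{y(0)^2}{y(\vartheta)^2}\partial_kR(0)+\int_0^\vartheta\frac{y(\vartheta_1)^2}{y(\vartheta)^2}\,h^2\partial_kW\,d\vartheta_1 ,
\]
where the argument $0$ means $\vartheta=0$. By (a), \eqref{Wbounds} and \eqref{gain}, the first term tends to zero and the integral is dominated. This gives compactness, convergence of $\partial_kR$, and $\partial_kR_\infty<0$.

Hence $A'/A$ and $(A'/A)'$ converge in $C^1_{\rm loc}$. The limit of $A'/A$ is $A_\infty'/A_\infty=R_\infty-\sigma'/\sigma$, where $A_\infty>0$ and
\begin{equation}\label{limitODE}
(\sigma^2A_\infty')'=(k^{-1}-\sigma\sigma'')A_\infty,\qquad\sigma^2A_\infty'\to0\quad\text{as }\vartheta\to0 .
\end{equation}

\emph{Step 4: A double zero.} The function $\sigma\sigma''=\vartheta^2(\frac12-\frac\vartheta3)(1-2\vartheta)$ is strictly log-concave on $(0,\frac12)$, vanishes at both ends, and is less than $\frac1{54}$. So $A_\infty'>0$ for $k\le54$, and (d) follows.

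For $k=10^6$ we have $1/(k\sigma^2)\le1$ on $[\frac1{16},\frac14]$. Thus $R_\infty(\frac14)\le\coth\frac3{16}<6$, whereas $\sigma'/\sigma=7.2$ at $\frac14$. So $A_\infty'(\frac14)<0$.

By \eqref{limitODE}, the zeros of $A_\infty'$ stay away from $\vartheta=0$. Let $k_*\in(54,10^6)$ be the least $k$ for which there is a zero $\vartheta_*\in(0,\frac12]$. At $k_*$ we have $\sigma^2A_\infty'\ge0$. Its derivative is positive at $\frac12$, so $\vartheta_*<\frac12$ and the zero is double. In particular $\sigma\sigma''(\vartheta_*)=1/k_*$. The function $\sigma^2A_\infty'$ must decrease somewhere before $\vartheta_*$, and there $\sigma\sigma''>1/k_*$. By log-concavity $(\sigma\sigma'')'(\vartheta_*)<0$, and so $(\sigma^2A_\infty')''(\vartheta_*)>0$.

Since also $\partial_kR_\infty<0$, the point $(k_*,\vartheta_*)$ is a nondegenerate zero of the limit of $(A'/A,(A'/A)')$. It therefore persists for large $P$, which proves (c).
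\end{proof}

\section{Inverting the Linearized Equation}\label{sec:linear}

In view of \eqref{variation}, we consider
\begin{equation}\label{lin}
\nabla X^T(J_{tt}+\cH J)+\nabla q=f,\qquad\dv Y=g,\qquad J=\nabla X\,Y .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $X$ be coercive and $T_0\le T\le1$. If $X,f,g$ are tame, then \eqref{lin} has a tame solution $(Y,\nabla q)$.

Suppose instead that $\|X-\id\|_k\lesssim_kP^{2k+1}$ for all $k$. Say that a function has \emph{size} $\eta$ if its $k$-th norm is $\lesssim_k\eta P^{C_1k}$ for all $k$. For $C_1$ a large absolute constant, data of size $\eta$ give a solution of size $\eta P^{C}$, with $C$ absolute.
\end{lemma}

\begin{proof}
Subtracting $\nabla\Delta^{-1}g$ from $Y$, we may assume $g=0$. By \eqref{coercive}, the form $\iint J_t\cdot\tilde J_t-\cH J\cdot\tilde J$ is coercive on admissible fields. The Lax--Milgram lemma gives a weak solution.

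For even $k$, the operator $(1-\Delta)^{k/2}$ preserves the symmetry, the constraint $\dv Y=0$ and the conditions at $t=0,T$. Apply the coercivity to $(1-\Delta)^{k/2}Y$, first with a Fourier truncation. Writing $|Y|_k$ for the norm in $H^1_tH^k_x$, we get
\[
|Y|_k\lesssim_kN_0^C\Big(\|f\|_k+\sum_{j<k}N_{k-j}|Y|_j\Big).
\]
Here $N_i$ bounds $i$ spatial derivatives of the coefficients of the form and of $\nabla X^{\pm1}$. Odd orders follow by interpolation.

For time derivatives, the equation expresses $\mathbb P(\nabla X^T\nabla X\,Y_{tt})$ through $Y_t$, $Y$ and $f$. This operator is coercive at each time, and it is inverted by the same estimate. Finally $\nabla q$ is read off from the equation. Both assertions follow by induction on the order.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $M$ exceed an absolute constant, let $P\to\infty$, and let $X$ satisfy (S1) and (S2). Then there is a $P$-moderate path $X^1$ with $P$-negligible residual such that
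\[
\|X^1-X\|_k\lesssim P^{C(k+1)-M/2}\qquad(k\le M),
\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
Extend $X-\id$ in time and cut off smoothly the space-time frequencies above $P^2$. The result $X^0$ satisfies $\|X^0-X\|_k\lesssim P^{2k+1-M}$ for $k\le M$, and $\|X^0-\id\|_k\lesssim P^{2k+1}$ for all $k$. It is coercive by Remark \ref{rem:stable}. Its residual is $\lesssim P^{C-M}$ in $L^2$, so by interpolation it has size $\eta=P^{C-M/2}$.

Now correct the residual repeatedly by Lemma \ref{lem:lin}, always linearizing at $X^0$. By \eqref{variation}, each new residual consists of products of the last correction with $\det\nabla X^0-1$ or with the corrections made so far. Each step therefore multiplies the size of the residual by $\eta P^C\le P^{-1}$. The diagonal argument completes the proof.
\end{proof}

\section{Thin Layers}\label{sec:layer}

Fix a scale $\Lambda$ and put $\iota=\exp(-\log^2\Lambda)$. Throughout this section we assume the following.
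\begin{enumerate}
\item[(L1)] $X$ is tame and coercive, and its residual is negligible.
\item[(L2)] $(s,n)$ are positively oriented label coordinates, tame with tame inverse, on a box $|s|,|n|\le s_0$ in $\{r>2\}$, where $s_0\succeq1$.
\item[(L3)] $A(s,t)>0$ solves \eqref{amp} on $n=0$. The derivatives of $\log A$ of positive order are tame, and $A(s,t')\preceq A(s,t)\preceq1$ for $t'\le t$.
\item[(L4)] For a fixed sign, at each $(s,t)$ either $A\le\iota$ or $\pm\Pi\succeq A$.
\end{enumerate}
We add a layer of amplitude $a$ and thickness $\epsilon$. The sign of $a$ is opposite to the sign in (L4), and $\Lambda^{-B}\le\epsilon\le|a|\le\Lambda^{-1}$ for some fixed $B$.

\subsection{Functions with a layer}

Let $\zeta$ be a primitive of the bump $\exp(-1/(1-x^2))1_{|x|<1}$. Put
\[
\chi(s)=\zeta'(s/s_0),\qquad\mu(n)=\zeta'(n/\epsilon),\qquad\fw=(\chi+\iota)A .
\]
We say that $f\in\cS^j$ if
\begin{equation}\label{S}
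\partial_{s,t}^i\partial_n^lf\preceq1+\epsilon^{j-l}\mu\qquad\text{for all }i,l .
\end{equation}
We say that $f\in\fw\cS^j$ if $f$ is supported in the box and these bounds hold with an extra factor $\fw$.

Every derivative of the bump $\zeta'$ is $\preceq\zeta'+\iota$. Hence $\zeta(n/\epsilon)\in\cS^0$, and the derivatives of $\chi A$ are $\preceq\fw$. The following rules come directly from \eqref{S}:
\begin{itemize}
\item tame factors, $\partial_s$ and $\partial_t$ preserve $\cS^j$, while $\partial_n$ lowers $j$ by one;
\item multiplication by $n$ and the integral $\int_0^n$ raise $j$ by one, for $j\ge-1$;
\item $\cS^0$ is an algebra, and $\cS^0\cS^{-1}\subset\cS^{-1}$.
\end{itemize}
Data for \eqref{lin} have \emph{order $j$} if $f_s\in\fw\cS^j$ and $f_n,g\in\fw\cS^{j-1}$.

\begin{lemma}\label{lem:layerlin}
If the data are the sum of tame data and data of order $j\ge0$, then \eqref{lin} has a solution $Y$ that is the sum of a tame field and a field in $\fw\cS^j$.
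\end{lemma}

\begin{proof}
For data of order $j$, put $Y^n=\int_0^ng$ and $q=\int_0^nf_n$. With its coefficients frozen at $n=0$, the $s$-equation has the form
\[
(|e|^2Y^s_t)_t-\gamma e_2Y^s=\tilde f,
\]
where $\tilde f$ is known and obeys the bounds of $\fw\cS^j$. Solve it by
\[
Y^s(t)=A(t)\int_0^t\frac1{|e|^2A^2}(t'')\int_0^{t''}A(t')\tilde f(t')\,dt'\,dt''.
\]
By (L3), this preserves the weight $\fw$. Now cut off $Y$ and $q$ for $|n|\ge s_0/2$.

The remaining errors in the $n$-equation and in the constraint contain no $n$-derivative of $Y$, so they lie in $\fw\cS^j$. The error in the $s$-equation has a factor $n$, so it lies in $\fw\cS^{j+1}$. The cutoff errors lie in every class. Thus the new data have order $j+1$.

Repeat this step a slowly increasing number of times. What remains is tame and compactly supported, and Lemma \ref{lem:lin} removes it.
\end{proof}

\subsection{Adding a layer}

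Below, $\omega$ is the meridional curl of the velocity and $\nabla\rho$ is the Eulerian gradient of $\rho=\varrho\circ X^{-1}$.

\begin{proposition}\label{prop:layer}
There is a moderate $\tilde X$ with negligible residual such that
\begin{equation}\label{expansion}
\tilde X=X+a\,\chi A\,\zeta(n/\epsilon)\phi(n)\,\partial_sX+aR_0+aR_1+a^2R_2 .
\end{equation}
Here $\phi$ is a tame cutoff equal to $1$ near $0$, $R_0$ is tame, $R_1\in\fw\cS^1$ and $R_2\in\fw\cS^0$. As quadratic forms,
\begin{equation}\label{Hup}
\tilde\cH\le\cH+O(a).
\end{equation}
At times when $A_t\succeq A$ on the whole box, we also have
\begin{equation}\label{omegasign}
-\operatorname{sgn}(a)\,\tilde\omega\ge-\Lambda^{o(1)},\qquad\nabla\tilde\rho\preceq1+|\tilde\omega| .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The expansion.} We look for $\tilde X=X+\sum_{j\le N}a^jJ_j$. By \eqref{amp}, the explicit term in \eqref{expansion} solves the homogeneous system \eqref{lin} up to data of order $1$. Lemma \ref{lem:layerlin} completes it to a solution $J_1$.

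For $j\ge2$, the coefficient of $a^j$ in the residual gives \eqref{lin} for $J_j$, with data built from $J_1,\dots,J_{j-1}$. The $s$-component of $\nabla\tilde X^T\tilde G$ contains no $n$-derivative. The $n$-component and the determinant are linear in $\partial_n\tilde X$. So the data are tame plus order $0$, and the lemma applies again.

The $k$-th norm of the final error is $\preceq|a|^{N+1}\epsilon^{-k-1}$, up to a negligible term. The diagonal argument gives \eqref{expansion}.

\emph{Step 2: The Hessian.} Let $\tilde e=\partial_s\tilde X=e+O(a)$, and write $\partial_n\tilde X=S\tilde e+b\tilde e^\perp$. Let $S_0,b_0$ be the corresponding coefficients for $X$. The volume constraint gives $b=b_0+O(a)\succeq1$. By \eqref{expansion},
\begin{equation}\label{shear}
S=S_0+a\chi A\mu/\epsilon+O(|a|+a^2\fw\mu/\epsilon),
\end{equation}
and these relations may be differentiated in $t$.

We have $\tilde H\tilde e=\partial_s\tilde G=He+O(a)$. By symmetry, only the normal entry of $\tilde H$ can change by more than $O(a)$. It is given by
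\[
b\,\tilde H(\tilde e^\perp,\tilde e^\perp)=\tilde e^\perp\cdot(\partial_n\tilde G-S\partial_s\tilde G).
\]
The coefficient of $a\chi\mu/\epsilon$ on the right is $e^\perp\cdot(AF'e-(Ae)_{tt}-A\partial_sG)$, which equals $\Pi$ by \eqref{dG}. Thus
\[
b\,\tilde H(\tilde e^\perp,\tilde e^\perp)=b_0H(e^\perp,e^\perp)+\frac{\mu}{\epsilon}\big(a\chi\Pi+O(a^2(\chi+\iota)A)\big)+O(a).
\]
The terms containing $\iota$ are negligible, and so is the whole middle term when $A\le\iota$. Otherwise $a\chi\Pi$ is negative and dominates $a^2\chi A$. This proves \eqref{Hup}.

\emph{Step 3: The vorticity.} Computing $\nabla\tilde X_t\nabla\tilde X^{-1}$ in the frame $\tilde e,\tilde e^\perp$ gives $\tilde\omega=-S_t/b+O(1)$. Also $\nabla\tilde\rho\preceq1+|S|$. Now \eqref{omegasign} follows from \eqref{shear}.
\end{proof}

\subsection{From a double zero to a new front}

\begin{proposition}\label{prop:ridge}
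Let $\Lambda=1/h$. Assume (L1)--(L4). Assume also that at $s=0$ and some time $t_*$ with $t_*-T_0\succeq1$ and $T-t_*\succeq1$,
\[
\Omega=\Omega_t=0,\qquad \Omega_{tt}\succeq1,\qquad|\Omega_s|\succeq1,\qquad A\succeq1 .
\]
Take $\epsilon=h^{40}$. Then there are $|a|=h^{36+o(1)}$, $t_1=t_*+O(h)$ and $\lambda=h^{-1+o(1)}$ with the following property. On $[0,t_1+h/2]$, the map $\tilde X$ satisfies \eqref{steer} on a radial segment. The segment is parametrized as in (S3) with $P=\lambda^{50}$, and its labels lie within $O(h)$ of the center of the box.
\end{proposition}

\begin{proof}
Apply the inverse function theorem to $\Omega(s,t)$ and $h^{-1}(\Omega(s,t+h)-\Omega(s,t))$. This gives $(s_1,t_1)$ within $O(h)$ of $(0,t_*)$ such that $A_t(s_1,\cdot)$ vanishes at $t_1$ and $t_1+h$.

From now on, quantities of $X$ are evaluated at the label $(s_1,0)$. Let $\hat A=A/A(t_1)$ and $t=t_1+h\vartheta$. For some $c>0$ with $c^{\pm1}\preceq1$, Taylor's formula and \eqref{amp} give
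\begin{equation}\label{Taylor}
\hat A-1=-ch^3\sigma\,(1+O(h)),\qquad e_2=-\frac{c\,h\,e_1^2}{\gamma}\,\sigma''+O(h^2).
\end{equation}
At the double zero $\Pi=\gamma e_1A$. So (L4) gives $|\gamma|,|e_1|\succeq1$ and $a\gamma e_1<0$.

Put $\Sigma(n)=a\chi(s_1)A(t_1)\mu(n)/\epsilon=O(h^{-4})$. Let $V(t)=\partial_nX+x_0e$, with the constant $x_0$ chosen so that $V(t_1)=v_0\be_2$. Since the coordinates are positively oriented, $v_0e_1\succeq1$.

Consider the radial line through $\tilde X(t_1,s_1,0)$. By \eqref{expansion}, for $|n|\le\epsilon$ its preimage is a curve $s=s_1+O(a)$ with tangent
\[
\partial_n+(x_0-\Sigma+O(h^{32}))\partial_s .
\]
The quantities of (S3) on this curve are therefore
\[
\tilde e=v_0^{-1}\big(V+\Sigma(\hat A-1)e\big)+O(h^{28}),\qquad\tilde\gamma=-\Sigma\gamma/v_0+O(1).
\]
All the errors keep their size under $\partial_\vartheta$, and under differentiation in $n/\epsilon$ along the curve. With $\gamma$ and $e_1$ evaluated at $t_1$, define
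\[
k=-\frac{\Sigma\,c^2h^4e_1^2}{\gamma v_0}\ge0,\qquad\lambda=\frac{|\gamma|}{c\,h\,|e_1|}.
\]
Choose $|a|$ so that $\max_nk=2\cdot10^6$. Then $k$ is a fixed multiple of $\zeta'(n/\epsilon)$. It maps a fixed compact interval of values of $n/\epsilon$ in $(0,1)$ diffeomorphically onto $[1,10^6]$.

On that interval, substituting \eqref{Taylor} gives \eqref{steer} with $\delta_i=O(h)$ in $C^3$. The segment is parametrized with speed $\epsilon h^{o(1)}\ge\lambda^{-50}$.
\end{proof}

\section{A Vortex Sheet of Unbounded Strength}\label{sec:sheet}

This section concerns the two-dimensional Euler equation and is independent of the preceding ones. Let $z(\alpha,t)\in\mathbb C$ be a vortex sheet parametrized by circulation, with $z_\alpha=e^w$ of period $2\pi$. Its strength, that is, the jump of the velocity, is $1/|z_\alpha|$. Put $\mathsf p=\int_0^{2\pi}e^w d\alpha$ and
\[
\cC_wf(\alpha)=\frac1{\mathsf p}\,\mathrm{p.v.}\!\int_0^{2\pi}\cot\frac{\pi(z(\alpha)-z(\alpha'))}{\mathsf p}\,f(\alpha')\,z_\alpha(\alpha')\,d\alpha' .
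\]
Thus $\cC_0$ is the Hilbert transform. The Birkhoff--Rott equation is
\begin{equation}\label{BR}
\bar z_t=\frac1{2i}\cC_w(e^{-w}).
\end{equation}
Let $c=|z_\alpha|^{-2}$. Since $\cC_w$ commutes with $e^{-w}\partial_\alpha$, equation \eqref{BR} is equivalent, up to a translation of $z$, to
\begin{equation}\label{BRw}
\bar w_t=\frac i2\,c\,e^{2w}\cC_w(e^{-2w}w_\alpha).
\end{equation}

We use one result from harmonic analysis. \emph{If the complex periodic functions $w,b$ are small in BMO, then $z$ is a chord-arc curve with bounded constant, and $e^b\cC_we^{-b}$ is uniformly bounded on $L^2$ and holomorphic in $(w,b)$.} This goes back to \cite{CM}. It follows from the John--Nirenberg inequality, the boundedness of the Cauchy integral on chord-arc curves \cite{Da}, and the weighted estimates of \cite{CF}. By the Schwarz lemma,
\begin{equation}\label{CMest}
\|e^b\cC_we^{-b}-\cC_0\|_{L^2\to L^2}\lesssim\|w\|_{BMO}+\|b\|_{BMO}.
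\end{equation}

\begin{theorem}\label{thm:sheet}
For every sufficiently small $\beta>0$ there are $\delta>0$ and a smooth, uniformly chord-arc solution of \eqref{BR} on $t<0$, with $\mathsf p=2\pi$, such that:
\begin{enumerate}
\item[(a)] $|w_t|+c|w_\alpha|\le C\beta/|t|$ and $c^2|w_{\alpha\alpha}|\le C\beta/t^2$, with $C$ absolute;
\item[(b)] each derivative of $z-\alpha$ and of $e^{-w}-1$ is $\lesssim(1+|t|^{-C})e^{\delta t}$, where $C$ depends on the order;
\item[(c)] $1/|z_\alpha(0,t)|\gtrsim|t|^{-5\beta/6}$ for $|t|\le1$.
\end{enumerate}
Moreover, let $f$ be periodic and supported in $-L\le t\le-\tau_0/2$. The linearization of \eqref{BR} with source $f$ has a periodic solution. On $t\le-\tau_0$, each derivative of this solution is bounded by $(L+|t|+1/\tau_0)^Ce^{\delta t}$ times a $C^N$ norm of $e^{-\delta t}f$, where $C,N$ depend on the order.
\end{theorem}

\subsection{The spaces}

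The linear part of \eqref{BRw} is elliptic in $(\alpha,t)$, so we may prescribe $\re w$ at $t=0$. We choose a logarithm. Let
\[
m=\big|1-\exp(i\alpha-|t|-|t|^{1/(1+2\beta)})\big|,\qquad w_0=\beta\log m,\qquad\ell=\frac{|t|}{1+|t|},\qquad d=\ell\,m^{-2\beta}.
\]
Here $\ell$ and $d$ are the local scales of time and of $\alpha$. We have $d\lesssim m$ and
\[
|d_\alpha|+|\ell\partial_tw_0|+\|w_0\|_{BMO}\lesssim\beta .
\]
Set $D=d\,\partial_\alpha$, $D_0=\ell\,\partial_t$, $\varsigma=|t|+\log|t|$ and $d\nu=d\alpha\,dt/(d\,\ell)$. For a small absolute $\delta$, define
\[
|f|_k=\sup_{\varsigma_0}e^{\delta\max(\varsigma_0,0)}\sum_{j\le k}\|D^jf\|_{L^2(d\nu;\,|\varsigma-\varsigma_0|\le1)},\qquad\|f\|=|Df|_4+|D_0f|_4 .
\]
Let $\mathcal X$ be the space of $f$ with $\|f\|<\infty$ and $\re f|_{t=0}=0$, modulo imaginary constants.

For small $t$, put $m_0=|t|^{1/(1+2\beta)}$, so that $m\approx|\alpha|+m_0$. The functions $Dw_0$, $D_0w_0$ and their $D$-derivatives are $\lesssim\beta(d+m_0)/m$, and $\int(d+m_0)^2m^{-2}d\alpha/d\lesssim1$. For large $|t|$ they decay like $\beta e^{-|t|}$. Hence $\|w_0\|\lesssim\beta$.

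For $f\in\mathcal X$ we have, at each time,
\begin{equation}\label{embed}
e^{\delta|t|}\Big(\sum_{j=1}^4\|D^jf\|_{L^2(d\alpha/d)}+\sum_{j=1}^3\|D^jf\|_\infty\Big)+\|\re f\|_\infty+\|f\|_{BMO}\lesssim\|f\| .
\end{equation}
The two sums are controlled by Sobolev's inequality at the scales $\ell$ and $d$. For $\re f$ we add Hardy's inequality in $t$ when $|t|\le1$, and integrate in $t$ afterwards.

For the BMO norm, take an interval $\mathcal I$. Move back in time by unit steps in $\varsigma$ until $\sup_{\mathcal I}d\ge|\mathcal I|$ or $|t|\ge1$. Each step changes $f$, in the mean over $\mathcal I$, by at most $C\|f\|(\sup_{\mathcal I}d/|\mathcal I|)^{1/2}$. These terms form a geometric series. At the last time, the oscillation of $f$ on $\mathcal I$ is controlled by $Df$.

\subsection{The linear estimate}

Define $\cM f=\overline{D_0f}-\frac i2d\,\cC_0f_\alpha$.

\begin{lemma}\label{lem:M}
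If $|g|_4<\infty$, then $\cM f=g$ has a solution $f\in\mathcal X$, depending linearly on $g$, with $\|f\|\lesssim|g|_4$.
\end{lemma}

\begin{proof}
Take the weight $\varpi=\exp(2\delta\max(\varsigma,0)-\delta|\varsigma-\varsigma_0|)$. Expanding the square gives
\[
\int|\cM f|^2\varpi\,d\nu=\int\Big(|D_0f|^2+\tfrac14|d\,\cC_0f_\alpha|^2\Big)\varpi\,d\nu+\int\varpi\,\partial_t\big\langle\re f,\,|\partial_\alpha|\im f\big\rangle\,dt .
\]
By \eqref{CMest}, $d\,\cC_0f_\alpha$ and $Df$ have comparable norms in $L^2(d\alpha/d)$. Integrate the last term by parts. There is no contribution from $t=0$, and $|\varpi_t|\le3\delta\varpi/\ell$. To control $\re f$, use Hardy's inequality in $t$ for $|t|\le1$ and Poincar\'e's inequality in $\alpha$ for $|t|\ge1$. For small $\delta$ the term is absorbed, and so
\begin{equation}\label{energy}
\int(|D_0f|^2+|Df|^2)\varpi\,d\nu\lesssim\int|\cM f|^2\varpi\,d\nu .
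\end{equation}

For existence, first let $g$ have compact support in time, and replace $m$ by $m+\eta$ with $\eta>0$. The coefficient $d/\ell$ is then bounded above and below. Deform it to $1$, where the problem is solved by Fourier series, and apply the method of continuity with $\varpi=1$. Estimate \eqref{energy} follows by truncating the weight. It is uniform in $\eta$ and in the support of $g$, so we can pass to the limit. Taking the supremum over $\varsigma_0$ gives the estimate at order zero.

For higher orders, let $S_j^0=d^{j+1}\cC_0d^{-j-1}$. Up to terms of lower order, $D^jf$ solves the same equation with $S_j^0$ in place of $S_0^0$. By \eqref{CMest} these operators differ by $O(\beta)$ on $L^2(d\alpha/d)$. Apply \eqref{energy} to $D^jf$ times a cutoff in $\varsigma$, successively for $j=1,\dots,4$. Difference quotients justify the computation.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheet}}

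Write $w=w_0+f$. Let $B_j=(j+2)w+(j+1)\log d$ and $S_j=e^{B_j}\cC_we^{-B_j}$. Then \eqref{BRw} reads
\begin{equation}\label{fixed}
\cM f=-\cM w_0+\frac i2\big(e^{-2\re f}S_0-S_0^0\big)Dw .
\end{equation}
By \eqref{CMest} and \eqref{embed}, for $j\le4$ the operator $e^{-2\re f}S_j-S_j^0$ has norm $\lesssim\beta+\|f\|$ on $L^2(d\alpha/d)$. We also have
\[
DS_jg=(DB_j)S_jg+S_{j+1}\big(Dg-(DB_j)g\big),
\]
and likewise for $S_j^0$. So every term of lower order carries an additional small factor.

With \eqref{embed}, this bounds the $|\cdot|_4$ norm of the last term in \eqref{fixed} by $C(\beta+\|f\|)^2$. That term is real analytic in $f$, and the bound holds for its complexification. Its derivative therefore has norm $\lesssim\beta+\|f\|$. The contraction principle gives a solution with $\|f\|\lesssim\beta$.

Now $\re w=w_0+O(\beta)$, which gives (c). Also $\ell c\approx d$, so \eqref{embed} and \eqref{BRw} give (a).

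For higher regularity, apply $\partial_\alpha^k$ to \eqref{BRw}. The operator $\cC_w$ is translation covariant and holomorphic in $w$. Thus each derivative that falls on it produces an $L^2$-bounded operator, with norm controlled by sup norms of derivatives of $w$. The top-order operator differs from $\cM$ by $O(\beta)$, independently of $k$. In the other terms, $\partial_\alpha^kw$ occurs at most linearly, and we absorb its sup norm by interpolation. Applying \eqref{energy} with a time cutoff gives, by induction on $k$, bounds $\ell^{-C_k}e^{\delta t}$. Time derivatives follow from the equation.

In particular, $w$ tends to a constant as $t\to-\infty$. We make it zero by the symmetry $z\mapsto\xi z(\alpha,t/|\xi|^2)$, $\xi\in\mathbb C$, and adjust $\delta$. After a translation we have (b).

The linearization of \eqref{fixed} is solved by a Neumann series, and the same induction bounds all derivatives of the solution $\dot w$. The variation $\int e^w\dot w\,d\alpha$ of the period is constant in time. We remove it with the homogeneous solutions $i$ and $1-2tw_t$, which come from the symmetry. Then $e^w\dot w$ has a periodic primitive $\dot z$, whose mean we determine by integrating from $t=-\infty$. \qed

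\subsection{Particles near the sheet}\label{sec:beads}

The sheet generates a planar Euler flow with continuous pressure $p$, irrotational above and below it. Let $\Xi^\pm(\theta,y,t)$, for $\pm y\ge0$, be the particle maps asymptotic to $(\theta\mp t/2,y)$ as $t\to-\infty$.

To describe the inside of a thin layer we also need particles that slide along the sheet under the force $-\nabla p$. For $|\eta|\le\frac12$, let $\Xi^0(\theta,\eta,t)=z(\alpha(\theta,\eta,t),t)$ be the sliding particle asymptotic to $(\theta+\eta t,0)$. Then $\Xi^0(\theta,\mp\frac12,t)=\Xi^\pm(\theta,0,t)$.

\begin{lemma}\label{lem:beads}
Each of the maps $\Xi^\pm,\Xi^0$ satisfies
\begin{equation}\label{rate}
|\partial_\theta\Xi_t|\le C\beta|t|^{-1}|\partial_\theta\Xi| .
\end{equation}
Each derivative of its difference from its asymptote is $\lesssim(|t|+|t|^{-1})^Ce^{\delta t}$ and decays rapidly in $y$. Also $|\partial_\theta\Xi|^{-1}\lesssim1+|t|^{-1}$.
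\end{lemma}

\begin{proof}
The conjugate velocity is holomorphic on each side, with boundary values $\bar z_t\mp1/(2z_\alpha)$. By Theorem \ref{thm:sheet}(a), its complex derivative is at most $C\beta/|t|$ on the sheet. The maximum principle gives \eqref{rate} for $\Xi^\pm$.

Write the velocity of a sliding particle as $z_t+\hat\eta\,c\,z_\alpha$. Its momentum conjugate to $\alpha$ is $z_t\cdot z_\alpha+\hat\eta$, and its Hamiltonian is $\frac12c\hat\eta^2-\frac12|z_t|^2+p$. The constants $\hat\eta=\pm\frac12$ describe the fluid on the two sides, so they are solutions. Subtracting their equation, we find that a field of sliding particles obeys
\[
\hat\eta_t+\tfrac12\partial_\alpha\big(c\,(\hat\eta^2-\tfrac14)\big)=0 .
\]
Hence $|\hat\eta|\le\frac12$. By Theorem \ref{thm:sheet}(a), along a characteristic the quantity $x=c\hat\eta_\alpha$ satisfies
\[
|\dot x+x^2|\le C\beta\big(|x|/|t|+t^{-2}\big).
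\]
It vanishes exponentially at $t=-\infty$, so $|x|\le2C\beta/|t|$ by comparison. Thus characteristics do not cross, and
\[
\partial_t\log\partial_\theta\Xi^0=w_t+\hat\eta cw_\alpha+(c\hat\eta)_\alpha
\]
is at most $C\beta/|t|$.

The other bounds follow by differentiating the equations for the trajectories and for $\hat\eta$. The resulting linear equations have coefficients $O(1/|t|)$ near $t=0$, and their sources are controlled by Theorem \ref{thm:sheet}(b).
\end{proof}

\section{Placing the Sheet in a Layer}\label{sec:glue}

In this section $X$ is a path produced by Proposition \ref{prop:layer} at the scale $1/|a|$, with thickness $\epsilon=\kappa^{-2}$, where $|a|=\kappa^{-o(1)}$. We assume the following.
\begin{enumerate}
\item[(K1)] The residual of $X$ is $\kappa$-negligible.
\item[(K2)] On the box, $A_t\ge|a|^{o(1)}$ for $T-\kappa^{-1/2}\le t\le T$.
\item[(K3)] There is a meridional disc $\mathcal B$ of small radius $r_0\ge|a|^{o(1)}$ such that $X(T)$ maps the box into $\frac12\mathcal B$. The image of the arc $n=0$ continues across $3\mathcal B$ and has tame tubular coordinates there.
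\end{enumerate}
Let $U$ be the closure of $X(T)^{-1}(3\mathcal B)$, and put
\[
\tau_0=|a|^{3/\beta},\qquad L=\log^2\kappa,\qquad t_w=T-L/\kappa .
\]
From here to the end of the section, the scale is $\Lambda=\kappa$. In particular $L$ and $1/\tau_0$ are $\preceq1$.

\begin{proposition}\label{prop:KH}
If $\beta$ is a sufficiently small constant, there is a moderate $\tilde X=X+O(\kappa^{-1})$ with negligible residual, equal to $X$ for $t\le t_w$, such that:
\begin{enumerate}
\item[(i)] at each time in $[T-2\tau_0/\kappa,T]$, some label in $U$ has $|\tilde X_t|\ge1/|a|$;
\item[(ii)] outside $U$, $\ \partial_x^i\partial_t^j(\tilde X-X)\preceq\kappa^{j-2}$;
\item[(iii)] $\displaystyle\int_{t_w}^T\!\int_U\tilde\cH(J,J)\le\frac1{10}\int_{t_w}^T\!\int_U|J_t|^2$ for every $J$ admissible for $\tilde X$.
\end{enumerate}
\end{proposition}

\subsection{Variables and classes}

Relabel the particles by their positions $x$ at time $T$. The change in $\nabla X^TG$ is a one-form and the change in $\det\nabla X$ is a density. The relabeling is moderate, so it suffices to make these changes negligible in the new labels, the first modulo gradients.

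Let $(s,n)$ now be tubular coordinates of the image curve, and call the old coordinates $(s^o,n^o)$. In \eqref{S}, replace $\mu$ by the indicator of a strip $|n|\le\epsilon_1$ with $\epsilon\le\epsilon_1\preceq\epsilon$. We call this strip the layer, and allow it to be enlarged by a bounded factor at each step.

The change of labels preserves $\cS^0$. Indeed, the passage from $(s^o,n^o)$ to $(s,n^o)$ is a reparametrization of class $\cS^0$ on each line $n^o=\text{const}$. At fixed $s$, the volume constraint expresses $\partial n/\partial n^o$ through $X$ and $\partial_{s^o}X$ alone. So this derivative lies in $\cS^0$ and is $\succeq1$, while $n=0$ on $n^o=0$.

With $\tau=\kappa(t-T)\in[-L,0]$, we can therefore write
\[
X=x+\kappa^{-1}Z^b,\qquad Z^b=\tau v(x)+\kappa^{-1}\cS^0,\qquad v=X_t(T)\in\cS^0,
\]
and everything is tame away from the layer.

The normal component of $v$ lies in $\cS^1$, by incompressibility. By \eqref{omegasign}, the tangential component is monotone across the layer up to $O(\epsilon)$. On the middle half of the box, its jump is $V(s)\ge|a|^{1+o(1)}$ by \eqref{expansion} and (K2). Orient $n$ so that this component decreases with $n$. Write it as $(\frac12+\eta)v^-+(\frac12-\eta)v^+$, where $v^\pm$ are tame extensions of its values on the two sides. On that part of the box we obtain
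\begin{equation}\label{jump}
v=V\eta\,\bt+\cS^1,\qquad\eta\in\cS^0,\qquad|\eta|\le\tfrac12+O(\epsilon),\qquad\eta=\mp\tfrac12\ \text{ for }\pm n\ge\epsilon_1 .
\end{equation}

Extend $V$ to a tame function $\succeq1$ along the curve, and replace $(s,n)$ by $(\int ds/V,\,n/V)$. On $n=0$, the vectors $\partial_sx,\partial_nx$ are then orthogonal and of length $V$. We use them as a frame, and introduce the fast variables $\theta=\kappa s$ and $y=\kappa n$.

A \emph{slow} function of class $\cS^j$ is now the sum of a tame function and a function in $\cS^j$ supported in $\mathcal B$. In its bounds, $\partial_t$ is replaced by $\partial_\tau$ and a factor $e^{\delta\tau}$ is included. A \emph{fast} function of class $\cF^j$ depends on $(s,\theta,y,\tau)$, has period $2\pi$ in $\theta$, is supported in $s$ where \eqref{jump} holds, and satisfies
\[
\partial_{s,\theta,\tau}^i\partial_y^lf\preceq e^{\delta\tau}\langle y\rangle^{-N}\big(1+\kappa^{l-j}1_{\rm layer}\big)\qquad\text{for all }i,l,N .
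\]
The layer has width $O(\kappa^{-1})$ in $y$. Cutting off near $\tau=-L$, or cutting off a fast function at a tame distance in $n$, causes negligible errors. We do both without comment.

For $\tilde X=X+\kappa^{-1}Z$ and a scalar $Q$, we must make the following quantities negligible:
\begin{equation}\label{N}
\begin{aligned}
\cN_i&=\partial_i\tilde X\cdot Z_{\tau\tau}+\kappa^{-1}\partial_iQ-\kappa^{-2}\partial_iZ\cdot G-\kappa^{-1}\partial_i\tilde X\cdot(\tilde F-F)\qquad(i=s,n),\\
\cN_0&=\det\nabla\tilde X-\det\nabla X .
\end{aligned}
\end{equation}
Let $\cE$ be the class of triples $(\cN_s,\cN_n,\cN_0)$ in
\[
\big(\cS^0\times\cS^{-1}\times\kappa^{-1}\cS^{-1}\big)+\big(\cF^0\times\cF^{-1}\times\cF^{-1}\big).
\]
As before, $\cN_s$ has no $n$-derivative, while $\cN_n$ and $\cN_0$ are linear in the $n$-derivatives. We use the rules
\[
(\cS^0+\cF^0)\,\cF^j\subset\cF^j\quad(j=0,-1),\qquad\kappa^{-1}\cS^{-1}\cF^0\subset\cF^{-1},\qquad n\cF^j\subset\kappa^{-1}\cF^j .
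\]
A function in $\cF^0$ that is supported in the layer lies in $\kappa^{-1}\cF^{-1}$.

It follows that, in any term with a fast factor, each of the following costs only a relative error $\kappa^{-1}$:
\begin{itemize}
\item replacing $\kappa^{-1}\partial_s$ by $\partial_\theta$;
\item freezing the frame and the radius $r$ at $n=0$;
\item replacing $Z^b$ by $(\eta\tau,0)$;
\item dropping the last two terms of $\cN_i$.
\end{itemize}
After these replacements, and with $Q=V^2q$, the system \eqref{N} is the planar Euler system
\begin{equation}\label{cell}
\partial_\theta\Xi\cdot\Xi_{\tau\tau}+\partial_\theta q=0,\qquad\partial_y\Xi\cdot\Xi_{\tau\tau}+\partial_yq=0,\qquad\partial_\theta\Xi\times\partial_y\Xi=1
\end{equation}
for $\Xi=(\theta+\eta\tau,y)+Z$. The variable $s$ is only a parameter.

\subsection{The leading term}

Extend $\Xi^\pm$ smoothly across $y=0$, and $\Xi^0$ slightly beyond $|\eta|=\frac12$. Put
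\[
\Xi_*(\theta,y,\eta,t)=\Xi^0(\theta,\eta,t)+\sum_\pm(\tfrac12\mp\eta)\big(\Xi^\pm(\theta,y,t)-\Xi^\pm(\theta,0,t)\big).
\]
Combine the pressures $p\circ\Xi^0$ and $p\circ\Xi^\pm$ in the same way.

We localize in $s$ by a delay. Let $\Delta(s)=\tau_0+L\psi(s)$. Here $\psi$ is tame, takes values in $[0,1]$, vanishes near the center of the box, and equals $1$ outside its middle quarter. Define
\[
\Xi=\Xi_*(\theta+\eta\Delta,\,y,\,\eta,\,\tau-\Delta),\qquad Z_0=\Xi-(\theta+\eta\tau,y).
\]
Where $\psi=1$ the field $Z_0$ is negligible, and we cut it off there. By Lemma \ref{lem:beads}, $Z_0\in\cF^0$.

Outside the layer, \eqref{cell} holds exactly. Inside it, $\Xi=\Xi^0+O(\kappa^{-1})$, and the first equation holds up to $\kappa^{-1}\cF^0$ by the definition of $\Xi^0$. In the other two equations, the large terms are $\eta_y$ times
\[
\partial_\eta\Xi^0\cdot\Xi^0_{tt}+\partial_\eta(p\circ\Xi^0),\qquad\partial_\theta\Xi^0\times\partial_\eta\Xi^0,
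\]
or $\eta_y\Delta$ times the first equation. They vanish because $\partial_\eta\Xi^0$ is tangent to the sheet. What is left lies in $\cF^0$ and is supported in the layer. The limits of the pressure as $y\to\pm\infty$ form a slow function in $\cS^0$, which contributes a further error in $\kappa^{-1}\cE$. Hence
\begin{equation}\label{first}
\cN(Z_0)\in\kappa^{-1}\cE .
\end{equation}

\subsection{The linearized cell problem}

After adding $J\cdot\Xi_{\tau\tau}$ to the pressure, the linearization of \eqref{cell} at $\Xi$ is
\begin{equation}\label{celllin}
\partial_i\Xi\cdot J_{\tau\tau}-\partial_i\Xi_{\tau\tau}\cdot J+\partial_iq=f_i\quad(i=\theta,y),\qquad\partial_\theta\Xi\times\partial_yJ-\partial_y\Xi\times\partial_\theta J=g .
\end{equation}

\begin{lemma}\label{lem:cell}
Let $(f_\theta,f_y,g)\in\cF^0\times\cF^{-1}\times\cF^{-1}$ with $\iint g\,d\theta\,dy=0$. Then \eqref{celllin} can be solved, up to $\kappa^{-1}$ times a triple in this class, with $J\in\cF^0$ and $q\in\cF^0+\cS^0$.
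\end{lemma}

\begin{proof}
All the losses below are powers of $L$ and $1/\tau_0$, so they are $\preceq1$. Derivatives in $s$ act on the data, on $\eta$ and on the delay $\Delta$, with the same effect.

\emph{Step 1: Inside the layer.} Let $\alpha$ be the sheet parameter of $\Xi^0$, and let $\bt,\bn$ be the frame of the sheet at $\alpha$. Let $\fd=\partial_y-c_1\partial_\theta$ be the $y$-derivative at fixed $\alpha$. Then $c_1=O(\kappa)$ and $\fd\Xi=O(1)$. All sliding particles at the same point have the same tangential acceleration, so
\[
\fd(\Xi_{\tau\tau})=\fd(\bn\cdot\Xi^0_{tt})\,\bn+O(1).
\]
Errors of size $O(1)$ in the layer are permitted in the last two equations of \eqref{celllin}. Given the first equation, they therefore reduce to
\begin{equation}\label{inner}
|\partial_\theta\Xi^0|\,\fd J_\bn=g,\qquad\fd q=J_\bn\,\fd(\bn\cdot\Xi^0_{tt})+f_y-c_1f_\theta .
\end{equation}
These determine $J_\bn$ and $q$ from their values on the lower side. Integrating across the layer gives the jump conditions
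\begin{equation}\label{jumps}
[J_\bn]=h_1,\qquad[q]+J^-_\bn\,[\partial_\bn p]=h_2 .
\end{equation}
Here $h_1,h_2$ are known, and all their derivatives are $\preceq e^{\delta\tau}$. The integral of $h_1$ along the sheet equals the integral of $g$ over the layer.

Write $J=Y\partial_\theta\Xi^0+J_\bn\bn$. Up to $O(\kappa^{-1})$, the first equation of \eqref{celllin} prescribes $(|\partial_\theta\Xi^0|^2Y_\tau)_\tau$ in terms of $f_\theta$, $q$ and $J_\bn$. We integrate it twice from $\tau=-\infty$.

\emph{Step 2: Outside the layer.} Extend the outer data smoothly up to $y=0$ from each side. Change $h_1$ by a constant $O(\kappa^{-1})$, so that the integrals of $h_1$ and of the extended $g$ still add up to zero. We solve \eqref{celllin} for $\Xi^\pm$ together with \eqref{jumps}.

Let $\dot u=\nabla\Xi\,\partial_\tau(\nabla\Xi^{-1}J)$ be the Eulerian variation of the velocity. The outer flows are irrotational. So the momentum equations hold if
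\[
\dot u=\nabla\Xi^{-T}\Big(\nabla\varphi+\int_{-\infty}^\tau f\Big),\qquad q=-\varphi_\tau .
\]
The constraint holds if the Eulerian divergence of $\dot u$ equals $g_\tau$. This is a Poisson equation for $\varphi$ on each side of the sheet. Take its bounded solution with zero boundary values, and recover $J$ by integrating in $\tau$.

This reduces us to $f=g=0$ with new data $h_1,h_2$. By the divergence theorem, the new $h_1$ has integral zero along the sheet. On the upper side we have
\[
\partial_\tau(|\partial_\theta\Xi^+|J_\bn)=|\partial_\theta\Xi^+|\,\dot u_\bn .
\]
So we can remove $h_1$ with a bounded harmonic $\varphi$ on that side, whose Neumann data have mean zero.

Only a pressure jump $h_2$ now remains. Suppose that a sheet moves with its Birkhoff--Rott velocity plus $h_2z_\alpha$. It is still a material curve for both sides, and Bernoulli's law gives it a pressure jump $h_2$, up to a fixed sign. So the remaining problem is the linearization of \eqref{BR} with a tangential source. Extend the source for a time $\tau_0/2$ beyond $\tau=0$ and apply Theorem \ref{thm:sheet}.

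At each of these three stages, $\dot u$ and $J$ decay rapidly in $y$, while $q$ tends rapidly to limits independent of $\theta$. These limits form the $\cS^0$ part of $q$.

\emph{Step 3: Matching.} Start \eqref{inner} from the lower outer solution, and continue it through a layer twice as wide. In the two added strips, $J_\bn$ and $q$ agree with the outer solutions up to $O(\kappa^{-1})$, by \eqref{jumps}. The same is true of $Y$, since it solves the same ordinary differential equation up to that error. A partition of unity in these strips produces only permitted errors.
\end{proof}

\subsection{The full expansion}

Suppose that $Z\in Z_0+\kappa^{-1}(\cS^0+\cF^0)$ and $\cN\in\kappa^{-j}\cE$ for some $j\ge1$. By \eqref{first}, this holds at the start. We add $\kappa^{-j}(\dot Z^{\rm slow}+\dot Z^{\rm fast})$ to $Z$, in three steps.

First let $g$ be the fast part of $\kappa^j\cN_0$. Move $(\iint g\,d\theta\,dy)\,\kappa\phi_0(\kappa y)$ from the fast part to the slow part, where $\phi_0$ is a bump of integral $1/(2\pi)$. This function lies in both $\cF^{-1}$ and $\kappa^{-1}\cS^{-1}$. The fast part now has integral zero.

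Next let $(f,g)$ be the slow part of $\kappa^j\cN$, and solve
\[
\dot Z^{\rm slow}_{\tau\tau}+\nabla q=-f,\qquad\dv\dot Z^{\rm slow}=-\kappa g .
\]
The data have order $0$. The proof of Lemma \ref{lem:layerlin} reduces them to tame data, with the ordinary differential equation replaced by two integrations from $\tau=-\infty$. Tame data are removed by the Helmholtz decomposition. So $\dot Z^{\rm slow}\in\cS^0$, and we add $\kappa^{1-j}q$ to $Q$.

By \eqref{N}, the slow residual is now in $\kappa^{-j-1}\cE$. The interaction of $\dot Z^{\rm slow}$ with $Z_0$ adds fast terms of order $\kappa^{-j}$. In the constraint the added term is $\partial_\theta Z_0\times\partial_y\dot Z^{\rm slow}$, which has mean zero in $\theta$.

Finally, Lemma \ref{lem:cell} applies to the resulting fast part and gives $\dot Z^{\rm fast}$. Every term not accounted for contains a factor $\kappa^{-1}$, a factor $Z-Z_0$, or a second factor of the correction. Hence $\cN\in\kappa^{-j-1}\cE$.

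The diagonal argument now gives $\tilde X$ with negligible residual. Outside $U$ only the slow corrections remain, which proves (ii).

For (i), take $s$ with $\psi=0$. The sheet time $\tau-\Delta$ lies in $[-3\tau_0,-\tau_0]$. By Theorem \ref{thm:sheet}(c), there are particles on the two edges of the layer whose velocities differ by at least
\[
cV\tau_0^{-5\beta/6}\ge|a|^{-3/2+o(1)} .
\]
One of the two has speed at least $1/|a|$.

\subsection{Coercivity}

It remains to prove (iii). We drop the tildes and work on $[t_w,T]\times U$. Let $v$ be the Eulerian velocity, $e=\partial_sX$, $\bt=e/|e|$ and $\bn=\bt^\perp$. By \eqref{rate} and the expansion,
\begin{equation}\label{erate}
|e_t|\le CK|e|,\quad\text{where } K=\frac{\beta}{T-t}\ge\frac{\beta\kappa}L;\qquad|e|^{\pm1}\preceq1,\qquad X_t\preceq1,\qquad X_{tt}\preceq\kappa .
\end{equation}
Any quantity $\preceq1$ is $o(K)$. The constants $C$ below do not depend on $\beta$ or $\kappa$.

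\emph{Step 1: The vorticity keeps its sign.} The vector $(\nabla v)\bt$ equals $e_t/|e|$, and the planar divergence of $v$ is $-v_2/r$. Hence
\begin{equation}\label{gradv}
|\nabla v+\omega\,\bt\otimes\bn|\le CK .
\end{equation}
Along a particle, $e\cdot\nabla\rho=\partial_s\varrho\preceq1$ is constant. Equation \eqref{axi} then gives, for $\rho_\bn=\bn\cdot\nabla\rho$,
\[
(\omega/r)_t\preceq1+|\rho_\bn|,\qquad(\rho_\bn/|e|)_t\preceq\kappa+|\omega|+|\rho_\bn| .
\]
The time interval has length $O(\kappa^{-1})$. By Gr\"onwall's inequality, both bounds in \eqref{omegasign} persist from $t_w$ to $T$. Also $\omega\preceq1$ outside $\mathcal B$.

\emph{Step 2: Splitting the Hessian.} In the meridional plane write
\[
H=H^\flat+(\operatorname{tr}H)\,\bn\otimes\bn,
\]
where $H^\flat$ is symmetric and trace-free, and $H^\flat e=He=-e_{tt}+O(1)$. In complex notation,
\[
H^\flat(J,J)=-\re\big(e_{tt}\bar J^2/\bar e\big)+O(|J|^2).
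\]
Integrate by parts in time along each particle. The boundary term at $T$ vanishes. At $t_w$ we have $e_t\preceq1$, so the boundary term is $\preceq|J(t_w)|^2\preceq\kappa^{-1}\int|J_t|^2dt$. Thus
\begin{equation}\label{flat}
\int H^\flat(J,J)\,dt\le C\int\big(K|J||J_t|+K^2|J|^2\big)dt+o(1)\int|J_t|^2dt .
\end{equation}
For the trace, take the planar divergence of \eqref{axi}. It gives
\[
\operatorname{tr}H=-\operatorname{tr}(\nabla v)^2+O(\kappa+|\nabla\rho|).
\]
The matrix $\bt\otimes\bn$ has square zero. So \eqref{gradv} and Step 1 imply
\begin{equation}\label{trace}
|\operatorname{tr}H|\le CK|\omega|+CK^2 .
\end{equation}

\emph{Step 3: A div--curl identity.} The term $K|\omega|$ is far too large for a pointwise argument. We claim that at each time, with norms in $L^2(U)$,
\begin{equation}\label{divcurl}
\int_U|\omega|J_\bn^2\le C\|J\|\|J_t\|+CK\|J\|^2 .
\end{equation}
Let $\dot v=\nabla X\,Y_t=J_t-J\cdot\nabla v$. Since $Y$ and $Y_t$ are divergence-free, in Eulerian variables there are stream functions with
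\[
\hat rJ=\nabla^\perp\Psi,\qquad\hat r\dot v=\nabla^\perp\Phi .
\]
Here $\hat r$ is the density of the transported volume, and it differs negligibly from $r$. We have
\[
\nabla^\perp\Phi=\hat rJ_t-\dv(v\otimes\hat rJ).
\]
On a disc, the $L^2$ norm of a function of mean zero is controlled by the $H^{-1}$ norm of its gradient (Ne\v cas' inequality). Normalizing $\Phi$ on $2\mathcal B$, we get
\[
\|\Phi\|_{L^2(2\mathcal B)}\le Cr_0\|J_t\|+C\|v\|_\infty\|J\| .
\]
Take a cutoff $0\le\phi\le1$ equal to $1$ on $\mathcal B$ and supported in $2\mathcal B$. Then
\[
\Big|\int\phi\,\hat r^2\,J\times\dot v\Big|=\Big|\int\Phi\,\nabla\Psi\times\nabla\phi\Big|\le C\|J\|\|J_t\|+o(K)\|J\|^2 .
\]
On the other hand, by \eqref{gradv},
\[
\big|J\times J_t-J\times\dot v-\omega J_\bn^2\big|\le CK|J|^2 .
\]
This bounds $\int\phi\hat r^2\omega J_\bn^2$. By Step 1, $\omega$ has one sign up to $o(K)$ and is $o(K)$ outside $\mathcal B$. So \eqref{divcurl} follows.

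\emph{Step 4: Conclusion.} Combine \eqref{flat}, \eqref{trace} and \eqref{divcurl}, and recall that $F'$ is bounded. Since $J(T)=0$, Hardy's inequality gives $\int K^2\|J\|^2dt\le4\beta^2\int\|J_t\|^2dt$. Therefore
\[
\int_{t_w}^T\!\int_U\cH(J,J)\le(C\beta+o(1))\int_{t_w}^T\|J_t\|^2dt .
\]
We fix $\beta$ so that $C\beta\le\frac1{20}$. This completes the proof of Proposition \ref{prop:KH}. \qed

\section{Constructing the Solution}\label{sec:final}

\subsection{The first state}\label{sec:start}

Choose a point where $\partial_3\varrho\ne0$. Choose a smooth, compactly supported, divergence-free meridional field $v$ with $\partial_3\varrho\,\partial_3v_2<0$ at that point. Solve \eqref{axi} forward and backward from $(v,\Gamma)$, calling the initial time $t_*=2T_0$. Let $X$ be the flow on $[0,4T_0]$ with $X(t_*)=\id$.

Take the axial segment through the point, with coordinate $s$. Solve \eqref{amp} with $A=1$ and $A_t=s$ at time $t_*$. At $(0,t_*)$ we have
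\[
\Omega=\Omega_t=0,\qquad\Omega_s=1,\qquad\Omega_{tt}=\gamma\,\partial_3v_2>0,\qquad\Pi=\gamma\ne0 .
\]
If $T_0$ and $s_0$ are small, then (L1)--(L4) hold, $|X-\id|\le\frac12$ and $\int\sup\cH_+dt\le\frac1{20}$.

Apply Proposition \ref{prop:ridge} with $h\to0$, and take $E=\emptyset$ and $P=\lambda^{50}=h^{-50+o(1)}$. By \eqref{expansion}, $\|\tilde X-\id\|_k\le h^{-40k-o(1)}$, and the residual is negligible. So (S1) holds for any given $M$ once $h$ is small. Condition (S2) follows from \eqref{Hup}. This proves the first assertion of Proposition \ref{prop:step}.

\subsection{The inductive step}

Fix $M$, and suppose that no $P_M$ exists. Then there is a sequence of $(P,M)$-states with $P\to\infty$, none of which has a successor. We construct successors along a subsequence. We use the scales
\[
P\ \ll\ 1/|a|\ \ll\ \kappa\ \ll\ 1/h' .
\]
Each is a power of the preceding one, with an exponent that tends to infinity slowly and is at most $\log P$. All of them are therefore at most $\exp(\log^4P)$. So the factor $\exp(-\lambda^{1/3})$ in Lemma \ref{lem:model}(b) is much smaller than $\iota$ at each of these scales.

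\emph{Step 1: Smoothing.} Lemma \ref{lem:smooth} gives $X^1$. If $M_0$ is large, then $X^1-X$ is $o(1/P)$ in $H^m$, and the quantities in (S2) and (S3) change by $o(1/P)$. Apply Lemma \ref{lem:model} to the arc $X^1(t_1)^{-1}(I)$.

\emph{Step 2: The layer that will roll up.} Choose $a$ so that $X^1$ is tame, with negligible residual, at the scale $1/|a|$. Center a box at the point $k=\frac32$ of the arc. As coordinates $(s,n)$ use $(r,-x_3)$ at time $t_1$. Take $r_0=P^{-C}$ and $s_0=P^{-2C}$ with $C$ large. Then (L1)--(L4) hold by Lemma \ref{lem:model}.

Proposition \ref{prop:layer} applies with $\epsilon=|a|^{2B}$ for every fixed $B$. Let $B\to\infty$ slowly and put $\kappa=|a|^{-B}$. We obtain a path $X^2$ with $\kappa$-negligible residual.

Near $s_*$, the difference $X^2-X^1$ is $a$ times a tame field. Consider the Riccati equation \eqref{OmegaPi}. By Lemma \ref{lem:model}(a), its linearization has integrating factor $(A(t')/A(t))^2\le P^C$. So $\Omega$ and its derivatives change by at most $|a|^{1-o(1)}$. Conclusions (a)--(c) of that lemma therefore persist near $s_*$, up to constant factors. We again call the double zero $(s_*,t_*)$.

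\emph{Step 3: The roll-up.} Shorten the time interval to $[0,t_*+\tau_0/\kappa]$. Lemma \ref{lem:model}(d) gives (K2). Our choice of $r_0$ and $s_0$ gives (K3), and keeps $U$ at a distance from $E$ and from $s_*$ that is at least a fixed negative power of $P$. Proposition \ref{prop:KH} produces $X^3$. Put $E'=E\cup U$.

By Proposition \ref{prop:KH}(ii), near $s_*$ the functions $e$, $\gamma$ and their $s$-derivatives change by at most $\kappa^{-2+o(1)}$. Their first time derivatives change by at most $\kappa^{-1+o(1)}$. By \eqref{OmegaPi}, the map $(\Omega,\Omega_t)$ then changes by at most $\kappa^{-2+o(1)}$ uniformly, and by at most $\kappa^{-1+o(1)}$ in $C^1$. The quotient $\Pi/A$ changes by at most $\kappa^{-1+o(1)}$.

So the gain, the sign of $\Pi$ and the nondegenerate double zero all persist, and the derivatives of $\log A$ are $\kappa$-moderate. The new time $t_*'$ of the double zero satisfies
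\begin{equation}\label{sync}
|t_*'-t_*|\le\kappa^{-2+o(1)}\ll\tau_0/\kappa .
\end{equation}
In particular, $t_*'$ precedes the final time by at least $\tau_0/(2\kappa)$. By Proposition \ref{prop:KH}(i), some label in $U$ has speed at least $1/|a|$ at time $t_*'$.

\emph{Step 4: The new front.} Choose $h'$ so that $X^3$ is tame, with negligible residual, at the scale $1/h'$. Take a box about the double zero that is disjoint from $E'$. We check below that $X^3$ is coercive. Proposition \ref{prop:ridge} then gives $X'$, $t_1'$, $T'=t_1'+h'/2$ and $P'=(h')^{-50+o(1)}$. Conditions (S1), with $M+1$, and (S3) follow as in Section \ref{sec:start}.

\emph{Step 5: Verification.} We follow (S2) through the construction. In Steps 2 and 4, inequality \eqref{Hup} increases the first quantity in (S2) by $o(1/P)$. In Step 3, outside $U$, the matrix $\cH$ changes by at most $\kappa^{o(1)}$ during a time $L/\kappa$. This again contributes $o(1/P)$.

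On $E$, each perturbation is smaller than every negative power of the preceding scale, in the norms of Remark \ref{rem:stable}. The same holds on $U$ for the perturbation of Step 4. For $X^3$ on $U$, the times before $t_w$ contribute at most $\frac1{10}\iint_U|J_t|^2$ by the pointwise bound. The later times contribute at most as much, by Proposition \ref{prop:KH}(iii). Hence all the intermediate paths are coercive. Since $P'\ge2P$, condition (S2) holds for the new state.

Properties (1) and (3) of Proposition \ref{prop:step} are now clear. For (2), note that on $[0,t_1]$ the roll-up has not begun. The terms of \eqref{expansion} that carry the weight $A$ are negligible there, by Lemma \ref{lem:model}(b). The remaining terms $aR_0$ are $o(1/P)$ in $H^m$.

For (4), the interval $[t_1',T']$ lies within $(h')^{1-o(1)}$ of $t_*'$, and the acceleration on $U$ is at most $(h')^{-o(1)}$. So the label found in Step 3 has speed at least $1/(2|a|)\ge P$ on the whole interval.

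We have found successors, which is a contradiction. Proposition \ref{prop:step} is proved. \qed

\subsection{Proof of Theorem \ref{main}}

Start from a $(P,M_0)$-state with $P\ge\max(P_{M_0},2)$, and apply Proposition \ref{prop:step} repeatedly. A $(P,M+1)$-state is also a $(P,M)$-state. We may therefore keep $M$ fixed until $P\ge P_{M+1}$, and only then increase it. This gives states $X^{(j)}$ with $M_j\to\infty$ and $\sum1/P^{(j)}\le1$. The nested intervals $[t_1^{(j)},T^{(j)}]$ shrink to a point $T$, and $t_1^{(j)}<T$ for all $j$.

By (2), the paths converge in $H^m([0,t]\times\R^3)$ for all $m$ and all $t<T$. By (S1), the limit $X$ has residual zero. Hence
\[
u=X_t\circ X^{-1}+r^{-1}(\Gamma\circ X^{-1})\,\be_\varphi
\]
solves \eqref{Euler} and belongs to $C^\infty([0,T);H^m)$ for every $m$. It is the unique such solution with datum $u(0)$.

By (4) and (3), for each $j$ there is a label whose speed is at least $P^{(j)}-1$ throughout $[t_1^{(j+1)},T)$. Therefore $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. \qed

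\section{Conclusion}

The unforced Euler equation can produce infinite velocity from smooth data of finite energy. The centrifugal instability supplies layers that are thin beyond any power of their amplitude, and the dynamics of a vortex sheet converts a power of this thinness into speed. Axial symmetry enters in an essential way through \eqref{divcurl}, which is a two-dimensional estimate.

Several questions remain. Our fast particles occupy a very small volume, and we do not know whether an $L^p$ norm of the velocity with $p<\infty$ can blow up. We also do not know whether the velocity can grow like a power of $(T-t)^{-1}$. Finally, the circulation around each rolled-up core tends to zero along the cascade, so any fixed viscosity should destroy this mechanism. An unforced Navier--Stokes singularity appears to require a way of regenerating circulation as well as speed.

\end{document}
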